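\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\acd}{acd}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{Tot}{Totaro's Theorem}

\begin{document}

\title{Analytic sheaves on complements of $q$-ample divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{intro}

Let $X$ be a quasi-projective scheme over $\CC$ and let $X^{\an}$ be the associated complex space. Write $\cd X$ for the least $q$ such that every coherent sheaf on $X$ has no cohomology above degree $q$. Define $\acd X$ in the same way, using all coherent analytic sheaves on $X^{\an}$. The two numbers agree when $X$ is projective and when $X$ is affine. Their comparison for other varieties goes back to Hartshorne \cite[Ch.~VI]{H1}, \cite{H2}. They may differ: Serre observed that the universal vector extension of an elliptic curve is Stein without being affine. The remaining question is whether one always has
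\begin{equation}\label{question}
\acd X\le \cd X\ .
\end{equation}
For $\cd X=0$ this is Cartan's Theorem B, and for $\cd X\ge\dim X-1$ it follows from a theorem of Siu \cite{Si}. As far as we know, it is open in the intermediate range.

A principal source of bounds on $\cd X$ is partial positivity of the boundary. A line bundle $L$ on a projective scheme $P$ is called {\it $q$-ample} if, for every coherent sheaf $\FF$,
\begin{equation}
H^i(P,\FF\otimes L^{\alpha})=0\quad\text{for } i>q \text{ and } \alpha\gg0
\end{equation}
(see \cite{DPS}, \cite{To}). If $D$ is an effective Cartier divisor with $\OO(D)$ $q$-ample, then $\cd(P- D)\le q$, as one sees by passing to the limit over the order of pole \cite[\S5]{O}. The analytic counterpart is due to Andreotti and Grauert \cite{AG}. If $P$ is smooth and $\OO(D)$ has a metric whose curvature has everywhere at most $q$ nonpositive eigenvalues, then $P-D$ is $(q+1)$-complete, and so $\acd(P-D)\le q$. Demailly, Peternell and Schneider \cite{DPS} asked whether every $q$-ample line bundle has such a metric. Ottem \cite{O} showed that it need not, with examples in which the topology of $P-D$ forbids $(q+1)$-completeness. We prove that the analytic vanishing theorem holds nevertheless.

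\begin{Thm}\label{main}
Let $P$ be a projective scheme over $\CC$, let $D$ be an effective Cartier divisor such that $\OO(D)$ is $q$-ample, and set $X=P-D$. Then
\begin{equation}
H^i(X^{\an},\FF)=0
\end{equation}
for all $i>q$ and all coherent analytic sheaves $\FF$ on $X^{\an}$.
\end{Thm}

No smoothness is assumed, and $\FF$ is not required to be algebraic or to extend across $D$. The theorem gives \eqref{question} for every $X$ which is the complement of a $(\cd X)$-ample divisor. This includes the complement of any ample subscheme, in the sense of \cite{O}, of any projective variety. We do not prove \eqref{question} for arbitrary $X$.

The difficulty is one of small divisors. An analytic cocycle has poles of all orders $k$ along $D$. It is not enough to know that each polar part is a coboundary, for the primitives have to be summed, and this requires them to grow at most exponentially in $k$. In the absence of a metric, we obtain the bound from arithmetic.

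Suppose the \v Cech differential has a singular value which is more than exponentially small. After passing to a thickening of $P$, we apply differential operators and produce a positive proportion of such singular values. This is a quantitative form of Bernstein's inequality \cite{Be}. On the other hand, the product of the nonzero singular values of an integer matrix is at least $1$, so few of them can be small. That observation is the basis of L\"uck's approximation theorem \cite{Lu}. Transcendental coefficients in the equations of $P$ are handled by a Diophantine lemma; for a related use of Diophantine approximation see \cite{Th}.

To reach sheaves which are not algebraic, we pass to a bundle of affine spaces $W$ with affine total space, as in \cite{J}. Every analytic cohomology class is obtained by integrating a closed relative form on $W$ over simplices in the fibers. Integration is itself an algebraic cocycle, independent of $\FF$. The exponential bound lets us split this cocycle by operators which converge on entire forms.

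Section \ref{cech} introduces the finite \v Cech complexes with which we work. The two estimates just described are proved in section \ref{estimates}, and are combined in section \ref{effective} to give the exponential bound. Theorem \ref{main} is deduced in section \ref{bundle}. Examples appear in section \ref{examples}, and section \ref{remarks} says what is missing for the general question.

\section{\v Cech complexes with bounded poles}\label{cech}

Set $L=\OO(D)$ and let $s$ be its canonical section. We use $q$-ampleness through the following result.

\begin{Tot}
Let $L$ be $q$-ample and $G$ ample on a complex projective variety $P$. There is a constant $C$ such that $H^i(P,L^{\alpha}\otimes G^{-n})=0$ whenever $i>q$, $n\ge1$ and $\alpha\ge Cn$.
\end{Tot}
\begin{proof} \cite[\S6]{To}. \end{proof}

\subsection{} We make two reductions. A coherent sheaf on $X^{\an}$ has a finite filtration whose quotients are sheaves on the reduced irreducible components. So it suffices to prove theorem \ref{main} for $P$ integral.

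Next, $P$ and $D$ are defined over a finite extension of a field $\QQ(\theta)\subset\CC$, where $\theta=(\theta_1,\dots,\theta_m)$ has algebraically independent coordinates. Regard a model of $P$ as a scheme over $\QQ(\theta)$ and extend scalars to $\CC$. The result is a disjoint union of conjugates of $P$ under automorphisms of $\CC$. The divisor is $q$-ample on each of them, and one of them is $P$. We replace $P$ by this union. Thus, through section \ref{bundle}, $P$ is a disjoint union of varieties, $X$ is dense in $P$, and $P$ and $D$ are defined over $\QQ(\theta)$.

Choose a very ample $G$ such that $G\otimes L$ is globally generated, a basis $\sigma_1,\dots,\sigma_r$ of $H^0(P,G)$, and a finite set of sections $u_1,u_2,\dots$ generating $G\otimes L$, with
\begin{equation}\label{ua}
u_a=s\sigma_a\qquad(1\le a\le r)\ .
\end{equation}
All choices are made over $\QQ(\theta)$. Let $S=\CC[\sigma,u]$ be the polynomial ring on these symbols, and let $N$ be the number of variables. A monomial has {\it bidegree} $(\alpha,n)$ if its degree in $u$ is $\alpha$ and its total degree is $n$. Let $J$ be the kernel of
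\begin{equation}
S\longrightarrow\bigoplus_{\alpha,n}H^0(P,L^{\alpha}\otimes G^n)\ .
\end{equation}
It is generated by bihomogeneous polynomials $g=(g_1,g_2,\dots)$ of positive degree with coefficients in $\ZZ[\theta]$. For $t\in\CC^m$, let $g_t$ be the result of substituting $t$ for $\theta$.

For a nonempty set $\tau\subset\{1,\dots,r\}$ put $\sigma_\tau=\prod_{a\in\tau}\sigma_a$. The open set $P_\tau=\{\sigma_\tau\ne0\}$ is affine, and for $\alpha\ge0$,
\begin{equation}\label{sections}
(S/J)[\sigma_\tau^{-1}]_{\alpha,n}=\Gamma(P_\tau,L^{\alpha}\otimes G^n)\ .
\end{equation}
For $n\ge 0$, the Koszul complex on the $\sigma_a^{n+1}$ resolves $G^n$ by sums of bundles $G^{-n'}$ with $0<n'\le r(n+1)$. Totaro's theorem therefore gives a constant $C$ such that, for all $n\in\ZZ$,
\begin{equation}\label{cone}
H^i(P,L^{\alpha}\otimes G^n)=0\quad\text{for } i>q,\ \ \alpha\ge C(|n|+1)\ .
\end{equation}

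Polynomials, Laurent polynomials and tuples of them are given the hermitian norm $\|\cdot\|$ in which the monomials are orthonormal. We write $\|\cdot\|_1$ for the sum of the absolute values of the coefficients. In degree $O(k)$ the two norms differ by a factor polynomial in $k$. Constants implied by $O(\cdot)$ depend only on choices fixed beforehand, and always $k\ge1$.

\begin{Lem}\label{division}
\begin{enumerate}
\item Fix a homogeneous map of finitely generated graded free modules over a polynomial ring whose variables have positive degrees. An element $f$ of the image, of degree at most $k$, has a preimage of norm at most $e^{O(k)}\|f\|$.
\item If $f\in J^b$ has degree at most $k$, then $f=\sum_{|\gamma|=b}g^{\gamma}w_\gamma$ with $\|(w_\gamma)\|\le e^{O(k)}\|f\|$, uniformly in $b$.
\end{enumerate}
\end{Lem}

\begin{proof}
Take a homogeneous Gr\"obner basis of the image. There is an additive integer weight on monomials for which the leading monomial of each basis element is strictly heavier than its other monomials \cite[Ch.~15]{E}. In degree at most $k$ the weight takes $O(k)$ values. Carry out the division algorithm in rounds, reducing at once all reducible terms of largest weight. Each round multiplies $\|\cdot\|_1$ by at most a constant, and there are $O(k)$ rounds. Thus the cofactors and the normal form of any $f$ have norm at most $e^{O(k)}\|f\|$. This proves (1).

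For (2), write the extended Rees algebra $S[\hbar,g/\hbar]$ as $S[T,\hbar]/\mathfrak p$, with $T_\nu\mapsto g_\nu/\hbar$. Give the variables of $S$ weight $2$, give $\hbar$ weight $1$, and give $T_\nu$ weight $2\deg g_\nu-1$. Then $\mathfrak p$ is a homogeneous prime not containing $\hbar$. Following \cite{BS}, use the weighted reverse lexicographic order with $\hbar$ last. No minimal generator of the initial ideal is then divisible by $\hbar$, so multiplication by $\hbar$ preserves normal forms.

Let $w$ be the normal form of $f/\hbar^b$. Then $\hbar^bw$ is the normal form of $f$, whence $\|w\|\le e^{O(k)}\|f\|$. The ideal $\mathfrak p$ is also homogeneous for the grading in which $T_\nu$, $\hbar$ and $S$ have degrees $1$, $-1$ and $0$. So every monomial of $w$ has degree at least $b$ in $T$. Substitute $T=g$ and $\hbar=1$, and absorb the surplus factors of $g$, of which there are $O(k)$, into the coefficients.
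\end{proof}

In both parts, homogeneity for further gradings may be retained by taking components.

Fix a finite graded free resolution of the Rees algebra $\bigoplus J^b$ over $S[T]$, beginning with $S[T]$ itself. Its part of degree $b\ge1$ in $T$ gives a resolution of $S/J^b$ by free $S$-modules,
\begin{equation}\label{resolution}
0\to E_\ell\overset{\partial}{\to}\cdots\overset{\partial}{\to}E_1\overset{\partial}{\to}E_0=S\ .
\end{equation}
Here $\ell$ is independent of $b$, the ranks grow polynomially in $b$, and the generators have bidegrees $(\alpha',n')$ with
\begin{equation}\label{shifts}
0\le\alpha'\le n'\le C_0b
\end{equation}
for a constant $C_0$. In degrees at most $k$, where $k\ge b$, the maps $\partial$ have norm $e^{O(k)}$. By lemma \ref{division}, they have right inverses of norm $e^{O(k)}$ on their images.

\subsection{} For a bigraded $S$-module $M$ and $d\ge1$, set
\begin{equation}
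K_d^i(M)=\bigoplus_{|\tau|=i+1}\sigma_\tau^{-d}S\otimes_S M\ ,
\end{equation}
with the \v Cech differential $\delta$. The functor $K_d$ is exact, and its limit over $d$ is the \v Cech complex. For an ideal $M\subset S$, $K_d(M)$ is a complex of Laurent polynomials which increases with $d$. We call $z\in K_d^i(S)$ a {\it cocycle mod $J^b$} if $\delta z\in K_d(J^b)$.

The following diagram chase will be used twice. Everything in it has a fixed bidegree $(\alpha,n)$, with $b+|n|\le\alpha\le d$.

\begin{Lem}\label{chase}
Let $i\ge1$ and $p_0\in\{0,1\}$. For $p\ge p_0$, let $M_p\subset K_d(E_p)$ be subcomplexes with $\partial M_{p+1}\subset M_p$. Assume that for every $w\in K_d^{i+p}(E_p)$ with $\delta w\in M_p$ there is a $y$ such that $w-\delta y\in M_p$ and $\|y\|\le e^{O(d)}\|w\|$. Let $z\in K_d^i(S)$ be a cocycle mod $J^b$. Then for $p\ge p_0$ there are $y_p\in K_d^{i+p-1}(E_p)$ and $v_p\in M_p$, of norm at most $e^{O(d)}\|z\|$, such that
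\begin{equation}\label{chase1}
\delta(z-\partial y_1)=\partial v_1\ .
\end{equation}
If $p_0=0$, then also $z=v_0+\delta y_0+\partial y_1$ and $\delta v_0=\partial v_1$.
\end{Lem}

\begin{proof}
Put $w_0=z$. Using the right inverses of $\partial$, choose successively $w_p\in K_d^{i+p}(E_p)$ with $\partial w_{p+1}=\delta w_p$. For $p>\ell$ set $w_p=y_p=v_p=0$. We define $y_p$ and
$$v_p=w_p-\partial y_{p+1}-\delta y_p$$
by descending induction. Since
$$\delta(w_p-\partial y_{p+1})=\partial(w_{p+1}-\delta y_{p+1})=\partial v_{p+1}\ ,$$
which lies in $M_p$ for $p\ge p_0$, the hypothesis provides $y_p$ with $v_p\in M_p$. The same identity for $p=0$ is \eqref{chase1}. The number of steps is bounded and each costs a factor $e^{O(d)}$.
\end{proof}

\begin{Prop}\label{exact}
There is a constant $C_1\ge2$ with the following properties. Let $b\ge1$, $\alpha\ge C_1(b+|n|)$, $d\ge2\alpha$ and $i>q$.
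\begin{enumerate}
\item The complex $K_d(S/J^b)_{\alpha,n}$ is exact in degree $i$.
\item If $z\in K^i_d(S)_{\alpha,n}$ is a cocycle mod $J^b$, then $z\equiv z_0+\delta y$ modulo $K_d(J^b)$, where $z_0\in K_{2\alpha}^i(S)_{\alpha,n}$ is a cocycle mod $J^b$, $y\in K_d^{i-1}(S)_{\alpha,n}$, and both have norm at most $e^{O(d)}\|z\|$.
\end{enumerate}
\end{Prop}

\begin{proof}
In bidegree $(\alpha,n)$, the complex $K_d(E_p)/K_{2\alpha}(E_p)$ is a direct sum of complexes, each belonging to one Laurent monomial with some $\sigma$-exponent less than $-2\alpha$. By \eqref{shifts}, the sum of the $\sigma$-exponents of this monomial is at least $-\alpha-|n|-C_0b\ge-2\alpha$. So some $\sigma_a$ has a nonnegative exponent, and inserting the index $a$ contracts the corresponding summand. Lemma \ref{chase}, with $p_0=0$ and $M_p=K_{2\alpha}(E_p)$, now gives (2).

The contraction also shows that $K_d(S/J^b)_{\alpha,n}$ has the same cohomology for all $d\ge2\alpha$, namely that of the \v Cech complex. To prove (1), it is therefore enough to treat the \v Cech complex of $J^a/J^{a+1}$ for $a<b$. Resolve $\bigoplus J^a/J^{a+1}$ by finitely generated graded free modules over $(S/J)[T]$, and take the part of degree $a$ in $T$. The first $r$ terms are sums of copies of $S/J$ with shifts $O(a+1)$. For $C_1$ large, they have no \v Cech cohomology above degree $q$ in bidegree $(\alpha,n)$, by \eqref{sections} and \eqref{cone}. Since the \v Cech complex vanishes in degrees $\ge r$, the same follows for $J^a/J^{a+1}$.
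\end{proof}

\section{Two estimates}\label{estimates}

\subsection{} Let $M(f)$ denote the Mahler measure of a polynomial $f$ in $m$ variables, that is, the geometric mean of $|f|$ on the unit torus. It is multiplicative, and by \cite{Ma},
\begin{equation}\label{mahler}
M(f)\le\|f\|_1\le2^{m\deg f}M(f)\ .
\end{equation}
For nonzero $f\in\ZZ[t_1,\dots,t_m]$ one has $M(f)\ge1$. Put
$$h(f)=\deg f+\log M(f)\ ,$$
and let $M_\rho(f)$ be the Mahler measure of $t\mapsto f(\theta+\rho t)$. The next lemma is proved by elimination, in the manner of Gelfond \cite{Ge}.

\begin{Lem}\label{diophantine}
Let $\theta\in\CC^m$ have algebraically independent coordinates and let $0<\varepsilon\le1$. There is a $\rho_0>0$ such that
\begin{equation}\label{lower}
M_\rho(f)\ge\rho^{\,\varepsilon h(f)}
\end{equation}
for all $\rho\le\rho_0$ and all nonzero $f\in\ZZ[t_1,\dots,t_m]$.
\end{Lem}

\begin{proof}
We use induction on $m$, the case $m=0$ being clear. Both sides of \eqref{lower} are multiplicative, so we may take $f$ irreducible. By induction we may assume that its degree $k$ in $t_m$ is positive. Write $h=h(f)$, so that $1\le k\le h$. Only finitely many $f$ have $h<4/\varepsilon$, and these satisfy \eqref{lower} for small $\rho$ because $f(\theta)\ne0$. So let $h\ge4/\varepsilon$, and suppose that $M_\rho(f)<\rho^{\varepsilon h}$.

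Let $R\in\ZZ[t_1,\dots,t_{m-1}]$ be the resultant of $f$ and $\partial f/\partial t_m$ with respect to $t_m$. Then $R\ne0$, and $h(R)\le Chk$ for a constant $C\ge1$ depending only on $m$. Expand $f=\sum_l a_l\,(t_m-\theta_m)^l$. On the polydisc of radius $\rho\le1$ about $(\theta_1,\dots,\theta_{m-1})$, \eqref{mahler} and Cauchy's inequality give
$$|a_l|\le e^{O(h)}\min(1,\rho^{\,\varepsilon h-l})\ .$$
Compute $R$ from the Sylvester matrix whose rows are indexed by the powers $(t_m-\theta_m)^l$, $0\le l\le2k-2$. In a row with $l+1\le\varepsilon h/2$, every entry is at most $e^{O(h)}\rho^{\,\varepsilon h/2}$. There are at least $\varepsilon k/4$ such rows. Hence
$$M_\rho(R)\le e^{O(hk)}\rho^{\,\varepsilon^2hk/8}\ .$$
The induction hypothesis, with $\varepsilon^2/(16C)$ in place of $\varepsilon$, gives $M_\rho(R)\ge\rho^{\,\varepsilon^2hk/16}$. These bounds are incompatible once $\rho$ is below a threshold independent of $f$.
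\end{proof}

\subsection{} Fix an integer $j\ge1$. In the Weyl algebra on variables $x_1,\dots,x_N$, put
\begin{equation}
Q_\mu=x^{\mu'}\Bigl(\frac1j\,\frac{\partial}{\partial x}\Bigr)^{\mu''}\ ,\qquad\mu=(\mu',\mu'')\in\mathbb N^{2N}\ .
\end{equation}
Let $\BB_l$ be the span of the $Q_\mu$ with $|\mu|\le l$, and take these as an orthonormal basis. Multiplication by one of the generators $x_a$, $j^{-1}\partial/\partial x_a$ has norm $O(1)$ on $\BB_{4j}$. So a word of length at most $4j$ in the generators has norm $e^{O(j)}$. The next proof adds estimates to Joseph's proof of Bernstein's inequality \cite[Ch.~9]{Co}.

\begin{Lem}\label{bernstein}
There is a constant $c>0$, depending only on $N$, such that for every $\kappa>0$ there is a $\kappa'$, independent of $j$, with the following property. Let $\varphi$ be a linear form on $\BB_{4j}$ with
$$|\varphi(1)|\ge e^{-\kappa j}\ ,\qquad|\varphi(Q_\mu)|\le e^{\kappa j}\quad(|\mu|\le 4j)\ .$$
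Then the matrix $\Phi=\bigl(\varphi(Q_\mu Q_\nu)\bigr)_{|\mu|,|\nu|\le2j}$ has distance at least $e^{-\kappa'j}$ from every matrix of rank at most $cj^N$.
\end{Lem}

\begin{proof}
Let $\Phi_0$ have rank $R$ and distance $\eta$ from $\Phi$. Regard both as bilinear forms on $\BB_{2j}$. Intersect $\BB_j$ with the left kernel of $\Phi_0$, and let $\pi_1$ be the orthogonal projection of $\BB_j$ onto the complement of this subspace. Define $\pi_2$ likewise from the right kernel. Both projections have rank at most $R$. For unit vectors $Q,H,Q'\in\BB_j$,
$$|\varphi(QHQ')-\varphi(\pi_1(Q)\,H\,\pi_2(Q'))|\le\eta\,e^{O(j)}\ .$$
So the linear map taking $H$ to the bilinear form $\varphi(QHQ')$ is within $\eta\,e^{O(j)}$ of a map of rank at most $R^2$.

For $|\gamma|\le j$, an iterated commutator with the generators gives an operator $D^\gamma$ such that
$$D^\gamma Q_\mu=j^{-|\gamma|}\frac{\mu!}{(\mu-\gamma)!}\,Q_{\mu-\gamma}\ ,$$
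the right side being zero unless $\gamma\le\mu$. Now $D^\gamma H$ is a sum of $2^{|\gamma|}$ terms $\pm QHQ'$, where $Q$ and $Q'$ are words of length at most $j$. Therefore the matrix
$$\Gamma=\Bigl(\frac{j^{|\mu|}}{\mu!}\,\varphi(D^\gamma Q_\mu)\Bigr)_{|\mu|,|\gamma|\le j}$$
is also within $\eta\,e^{O(j)}$ of a matrix of rank at most $R^2$. But $\Gamma$ is the matrix of multiplication by
$$F=\sum_{|\nu|\le j}\varphi(Q_\nu)\frac{j^{|\nu|}}{\nu!}\,\zeta^\nu$$
on $\CC[\zeta_1,\dots,\zeta_{2N}]$, modulo terms of degree greater than $j$.

We bound $\Gamma$ from below on polynomials $f$ of degree at most $j/2$. Write $F=F'+F''$, where $F'$ consists of the terms of degree at most $j/2$. For $0<\epsilon\le1$ put $|f|_\epsilon=\|f(\epsilon\zeta)\|_1$. By \eqref{mahler},
$$|F'f|_\epsilon\ge2^{-2Nj}\,|F'|_\epsilon\,|f|_\epsilon\ge2^{-2Nj}e^{-\kappa j}\,|f|_\epsilon\ ,$$
and $F'f$ is unaffected by the truncation. Also $|F''|_\epsilon\le\epsilon^{j/2}e^{(\kappa+2N)j}$. Taking $\epsilon$ small in terms of $\kappa$ and $N$, we obtain $\|\Gamma f\|\ge e^{-\kappa_1j}\|f\|$, with $\kappa_1$ independent of $j$.

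These $f$ form a space of dimension greater than $c^2j^{2N}$, where $c^{-2}=4^N(2N)!$. If $R\le cj^N$, this space meets the kernel of any matrix of rank at most $R^2$. Hence $\eta\,e^{O(j)}\ge e^{-\kappa_1j}$.
\end{proof}

\section{Effective vanishing theorem}\label{effective}

We can now add a bound to the first part of proposition \ref{exact}.

\begin{Thm}\label{ev}
For each $i>q$ there is a constant $C$ with the following property. Let $b\ge1$, $\alpha\ge C(b+|n|)$ and $d\ge C\alpha$. If $z\in K^i_d(S)_{\alpha,n}$ is a cocycle mod $J^b$, then there is a $y\in K_d^{i-1}(S)_{\alpha,n}$ such that
\begin{equation}
z-\delta y\in K_d(J^b)\ ,\qquad\|y\|\le e^{Cd}\|z\|\ .
\end{equation}
\end{Thm}

\begin{proof}
We use descending induction on $i$, the statement being empty for $i\ge r$. Let $C_2\ge C_1$ be an integer which serves for all degrees greater than $i$. Put
$$C_3=(C_2+1)(C_0+9)\ ,\qquad j=\lfloor\alpha/C_3\rfloor\ .$$
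By taking $C$ large we may assume $b+|n|\le j$. Set
\begin{equation}
d_0=C_2\alpha\ ,\qquad d_1=d_0+4j\ ,\qquad d_2=d_0+6j\ .
\end{equation}
These numbers are $O(j)$. In what follows, the implied constants are independent of $C$ and of the parameters $\kappa$, $\varepsilon$ and $\rho$.

\medskip
\noindent{\bf Claim.} For every $\kappa>0$ there is a $\rho>0$, independent of $\alpha$, $n$ and $b$, with the following property. Every cocycle $z\in K_{2\alpha}^i(S)_{\alpha,n}$ mod $J^b$ with $\|z\|\le1$ can be written in $K_{d_2}(S)_{\alpha,n}$ as
\begin{equation}\label{approx}
z=\delta y+z'+z''\ ,\qquad z'\in K_{d_2}(J^b)\ ,\quad\|y\|\le\rho^{-j}\ ,\quad\|z''\|\le e^{-\kappa j}\ .
\end{equation}

The claim implies the theorem. Indeed, $z''$ is again a cocycle mod $J^b$. For a suitable fixed $\kappa$, proposition \ref{exact}(2) replaces it by a cocycle in $K_{2\alpha}(S)$ of norm at most $1/2$, at a cost $e^{O(j)}$. Iterating and summing a geometric series, we find a primitive of $z$ modulo $K_{d_2}(J^b)$, lying in $K_{d_2}(S)$, whose norm is at most exponential in $j$. Enlarge $C$ so that $C\alpha\ge d_2$. A cocycle in $K_d(S)$, $d\ge C\alpha$, is reduced to the case just treated by one more application of proposition \ref{exact}(2).

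To prove the claim, fix $\kappa$, let $0<\rho<1$, and suppose that some $z$ has no expression \eqref{approx}. We shall reach a contradiction when $\rho$ is small. The right sides of \eqref{approx} form a closed convex balanced set. So there is a linear form $\lambda$ of norm $1$ on $K^i_{d_2}(S)_{\alpha,n}$ which vanishes on $K_{d_2}(J^b)$ and satisfies $|\lambda(z)|>\rho^{-j}\|\lambda\circ\delta\|+e^{-\kappa j}$. In particular,
\begin{equation}\label{lambda}
|\lambda(z)|>e^{-\kappa j}\ ,\qquad\|\lambda\circ\delta\|<\rho^{j}\ .
\end{equation}
Extend $\lambda$ by zero to the other bidegrees.

\medskip
\noindent{\it Thickening the cocycle.} Apply lemma \ref{chase} with $d=d_0$, $p_0=1$ and $M_p=K_{d_0}(J^{6j}E_p)$. Its hypothesis is the theorem in degree $i+p>i$, applied to each component of $E_p$. This is permitted by \eqref{shifts} and the choice of $C_3$. We obtain $\tilde z=z-\partial y_1\in K^i_{d_0}(S)$ with
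\begin{equation}\label{thick}
\delta\tilde z\in K_{d_0}(J^{b+6j})\ ,\qquad\|\tilde z\|\le e^{O(j)}\ ,\qquad\lambda(\tilde z)=\lambda(z)\ .
\end{equation}

\noindent{\it Differentiating.} The Weyl algebra of $S$ acts on cochains and commutes with $\delta$. An element of $\BB_l$ maps $K_d(J^a)$ into $K_{d+l}(J^{a-l})$, and it changes each component of the bidegree by at most $l$. On Laurent polynomials with exponents $O(j)$, its generators have norm $O(1)$. Hence
$$\varphi(Q)=\lambda(Q\tilde z)\ ,\qquad Q\in\BB_{4j}\ ,$$
satisfies the hypotheses of lemma \ref{bernstein}, with a constant depending on $\kappa$ but not on $\rho$ or $j$. Let $\kappa'$ be given by that lemma.

Let $\KK$ be the sum of the parts of $K_{d_1}(S)$ whose bidegree differs from $(\alpha,n)$ by at most $2j$ in each component. Then $\dim\KK=O(j^N)$. For $|\mu|,|\nu|\le2j$, put
$$\lambda_\mu=\lambda\circ Q_\mu\in(\KK^i)^*\ ,\qquad z_\nu=Q_\nu\tilde z\in\KK^i\ .$$
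These have norm $e^{O(j)}$, and $\Phi=(\lambda_\mu(z_\nu))$. Set $b'=b+3j$. By \eqref{lambda} and \eqref{thick},
\begin{equation}\label{three}
\lambda_\mu|_{K_{d_1}(J^{b'-j})}=0\ ,\qquad\|\lambda_\mu\circ\delta\|\le\rho^je^{O(j)}\ ,\qquad\delta z_\nu\in K_{d_1}(J^{b'+j})\ .
\end{equation}

\noindent{\it Moving the parameter.} For $t\in\CC^m$ define
\begin{align}
A_t(y,w)&=\delta y+\sum_{|\gamma|=b'}g_t^\gamma w_\gamma\ \in\KK^i\ ,& y&\in\KK^{i-1}\ ,\\
B_t(x,w)&=\delta x-\sum_{|\gamma|=b'}g_t^\gamma w_\gamma\ \in\KK^{i+1}\ ,& x&\in\KK^{i}\ .
\end{align}
Here $w_\gamma$ ranges over the cochains in $K_{d_1}(S)$ of the appropriate degree and bidegrees. The entries of $A_t$ and $B_t$ are polynomials in $\ZZ[t]$ of degree $O(j)$ and norm $e^{O(j)}$. Both matrices have size polynomial in $j$ and rank $O(j^N)$. Proposition \ref{exact}(1) applies to $S/J^{b'}$ in every bidegree occurring in $\KK$. It says that for $t=\theta$,
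\begin{equation}\label{implication}
B_t(x,w)=0\quad\Longrightarrow\quad x\in\operatorname{im}A_t\ .
\end{equation}
This is a statement of linear algebra over $\QQ(\theta)$. It therefore holds for every $t$ with algebraically independent coordinates. Call such points {\it generic}; they are dense in $\CC^m$.

Let $t$ lie in the polydisc of radius $\rho$ about $\theta$, so that $\|g_t-g\|=O(\rho)$. Expand $g_t^\gamma$, $|\gamma|=b'$, using $g_t=g+(g_t-g)$. Each term either lies in $J^{b'-j}$ or has at least $j$ factors from $g_t-g$. So \eqref{three} gives
\begin{equation}\label{nearA}
\|\lambda_\mu\circ A_t\|\le\rho^je^{O(j)}\ .
\end{equation}
Similarly, use lemma \ref{division}(2) to express $\delta z_\nu$ in terms of the $g^\gamma$ with $|\gamma|=b'+j$, and substitute $g=g_t+(g-g_t)$. This gives $w_\nu$ of norm $e^{O(j)}$ with
\begin{equation}\label{nearB}
\|B_t(z_\nu,w_\nu)\|\le\rho^je^{O(j)}\ .
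\end{equation}

\noindent{\it Counting singular values.} For each of the two polynomial matrices choose a nonzero minor of maximal order, and let $\Delta\in\ZZ[t]$ be their product. Then $h(\Delta)=O(j^{N+1})$. Given $\varepsilon$, and $\rho$ small enough, lemma \ref{diophantine} provides a generic $t$ in the polydisc with $|\Delta(t)|\ge\frac12\rho^{\,\varepsilon h(\Delta)}$.

Call a singular value of $A_t$ or $B_t$ {\it small} if it is nonzero and less than $\rho^{j/2}$. Let $R$ be the total number of small singular values. The product of all the nonzero singular values of the two matrices is at least $|\Delta(t)|$, and each of them is at most $e^{O(j)}$. Thus
$$\tfrac12\,\rho^{\,\varepsilon h(\Delta)}\le\rho^{\,Rj/2}\,e^{O(j^{N+1})}\ ,$$
so that $R=O(\varepsilon+1/|\log\rho|)\,j^N$. Choosing first $\varepsilon$ and then $\rho$ small, we have $R\le cj^N$.

Decompose $\lambda_\mu=\lambda_\mu^0+\lambda_\mu^1+\lambda_\mu^2$ orthogonally, according to whether the singular value of $A_t$ is zero, small, or at least $\rho^{j/2}$. Decompose $(z_\nu,w_\nu)$ in the same way with respect to $B_t$, and let $z_\nu^0,z_\nu^1,z_\nu^2$ be the first components of the three parts. By \eqref{nearA} and \eqref{nearB}, $\lambda^2_\mu$ and $z^2_\nu$ have norm at most $\rho^{j/2}e^{O(j)}$. The form $\lambda^0_\mu$ kills the image of $A_t$, so $\lambda^0_\mu(z^0_\nu)=0$ by \eqref{implication}. Hence $\Phi$ is within $\rho^{j/2}e^{O(j)}$ of the matrix
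$$\bigl(\lambda^1_\mu(z_\nu)+\lambda^0_\mu(z^1_\nu)\bigr)\ ,$$
whose rank is at most $R\le cj^N$. For $\rho$ small enough, independently of $j$, this distance is less than $e^{-\kappa'j}$. That contradicts lemma \ref{bernstein} and proves the claim.
\end{proof}

\noindent{\bf Remark.} Only the case $b=1$ is used below, but the proof requires the thickenings. They make room for the differential operators, and they turn a displacement $\rho$ of the parameter into an error $\rho^j$.

\section{The affine bundle}\label{bundle}

\subsection{} Let $Y\to X$ be the complement of the zero section in $G^{-1}|_X$. The $\sigma_a$ and the $u_l/s$ are functions on $Y$. The open set $Y_\tau=\{\sigma_\tau\ne0\}$ is affine, and by \eqref{sections} the substitution $u_l\mapsto u_l/s$ gives a surjection
\begin{equation}\label{onto}
S[\sigma_\tau^{-1}]\longrightarrow\OO(Y_\tau)\ .
\end{equation}
Say that a function on $Y_\tau$ has {\it size at most $k$} if it is the image of a Laurent polynomial $f$ with $\|f\|_1\le e^k$, in each monomial of which the absolute values of the exponents add up to at most $k$. Sizes are subadditive under multiplication, and a sum of $l$ functions of size at most $k$ has size at most $k+\log l$.

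A {\it bundle of size at most $k$} is a vector bundle on $Y$ of rank at most $e^k$, with a basis over each $Y_a$, such that the entries of all transition matrices have size at most $k$. Cochains are taken with respect to the covering $\{Y_a\}$. The size of a cochain is measured on $Y_\tau$ by its coordinates in the basis of index $\min\tau$.

\begin{Prop}\label{bundles}
Let $i>q$. In a bundle of size at most $k$, every $i$-cocycle of size at most $k$ is the coboundary of a cochain of size $O(k)$. The implied constant is independent of the bundle.
\end{Prop}

\begin{proof}
Consider first $\OO_Y$. Splitting the cocycle according to total degree, we may assume that it is represented by Laurent polynomials of total degree $n$, with $|n|\le k$. Choose $\alpha=O(k)$, $\alpha\ge k$, as required by theorem \ref{ev} for $b=1$. On $Y_\tau$, with $a=\min\tau$, multiply each monomial of $u$-degree $l$ by $(u_a/\sigma_a)^{\alpha-l}$. By \eqref{ua} this does not change its image under \eqref{onto}.

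We obtain a cochain $z$ of bidegree $(\alpha,n)$. Viewed as sections of $L^\alpha\otimes G^n$, the components of $\delta z$ vanish over $X$, and hence vanish identically. Thus $\delta z\in K_d(J)$ for $d>k+\alpha$. Apply theorem \ref{ev} with $d=O(k)$ and map the primitive to $Y$.

For a general bundle $\VV$ we use descending induction on $i$. After multiplication by $\sigma_a^{k+1}$, the basis of $\VV$ over $Y_a$ extends to sections over $Y$ which vanish where $\sigma_a=0$. Taking all $a$ together gives an exact sequence
$$0\longrightarrow\VV'\longrightarrow\bigoplus_{a=1}^r\OO_Y^{\,\operatorname{rk}\VV}\longrightarrow\VV\longrightarrow0\ .$$
Over $Y_a$, the $a$-th summand maps isomorphically onto $\VV$. This splits the sequence there and identifies $\VV'$ with the sum of the other summands. In this way $\VV'$ is a bundle of size $O(k)$.

Using the local splittings, lift the given cocycle to a cochain $\hat z$ of size $O(k)$ in the middle term. Then $\delta\hat z$ is an $(i+1)$-cocycle of $\VV'$. By induction it equals $\delta w$ for a cochain $w$ of $\VV'$ of size $O(k)$. Apply the first case to the components of $\hat z-w$, and project to $\VV$.
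\end{proof}

\subsection{} Define
\begin{equation}
W=\Bigl\{(x,\xi)\in Y\times\CC^r\ \Big|\ \sum\sigma_a(x)\xi_a=1\Bigr\}\overset{\pi}{\longrightarrow}Y\ .
\end{equation}
Since $\sigma:Y\to\CC^r-\{0\}$ is an affine morphism, $W$ is affine over the quadric $\sum\sigma_a\xi_a=1$ in $\CC^{2r}$. So $W$ is affine. Over $Y_a$, the functions $\xi_{a'}$, $a'\ne a$, identify $W$ with $Y_a\times\CC^{r-1}$. Let $p_a$ be the zero section of this chart. The changes of chart are affine on the fibers, with coefficients of bounded size.

Fix $i>q$. Let $Z$ be the $\OO_Y$-module of closed relative algebraic $i$-forms on $W$, and let $Z_k\subset Z$ be the vector bundle of forms whose coefficients have degree at most $k$ in $\xi$. Choose an orthonormal basis of homogeneous closed polynomial $i$-forms on $\CC^{r-1}$. It gives a basis of $Z$ over each $Y_a$. With these bases, $Z_k^*$ and $(Z_k/Z_{k'})^*$, $k'<k$, are bundles of size $O(k)$.

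For $\tau=\{a_0<\dots<a_i\}$ and a relative $i$-form $\omega$, set
\begin{equation}\label{integral}
I_\tau(\omega)=\int_{[p_{a_0},\dots,p_{a_i}]}\omega\ ,
\end{equation}
the integral being taken over the affine simplex with these vertices in each fiber. By Stokes' theorem, $I$ is an $i$-cocycle with values in $\mathcal{H}om(Z,\OO_Y)$. On a basis form of degree at most $k$, the value of $I_\tau$ is a polynomial in the $1/\sigma_a$, $a\in\tau$, of size $O(k)$.

\begin{Prop}\label{split}
There is a cochain $y$ with values in $\mathcal{H}om(Z,\OO_Y)$ such that $I=\delta y$, and such that its values on basis forms of degree at most $k$ have size $O(k)$.
\end{Prop}

\begin{proof}
Let $\Lambda$ and $R$ be large integers, and put $k_\nu=\Lambda^\nu$. We construct cochains $y_\nu$ with three properties:
\begin{enumerate}
\item $I-\delta y_\nu$ vanishes on $Z_{k_\nu}$;
\item each component of $y_\nu$ vanishes on the basis forms of degree greater than $k_\nu$, in the chart used to measure its size;
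\item its values on the other basis forms have size at most $Rk_\nu$.
\end{enumerate}
For $\nu=0$, apply proposition \ref{bundles} to $Z_1^*$ and take $R$ large.

Given $y_\nu$, we may regard $I-\delta y_\nu$ as a cocycle of $(Z_{k_{\nu+1}}/Z_{k_\nu})^*$. Forming $\delta y_\nu$ involves one change of chart, so this cocycle has size at most $Rk_\nu+O(k_{\nu+1})$. By proposition \ref{bundles}, it has a primitive of size at most $C(Rk_\nu+k_{\nu+1})$, with $C$ independent of $\Lambda$, $R$ and $\nu$. If $\Lambda\ge2C$ and $R\ge2C$, this size is at most $Rk_{\nu+1}$. Extend the primitive by zero on basis forms of degree greater than $k_{\nu+1}$, and add it to $y_\nu$ to obtain $y_{\nu+1}$.

The two cochains $y_\nu$ and $y_{\nu+1}$ agree on $Z_{k_\nu}$, so the sequence has a limit $y$, and $\delta y=I$. On a basis form of degree $k\ge1$, its values have size at most $R\Lambda k$.
\end{proof}

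\begin{proof}[Proof of theorem \ref{main}]
All spaces are now taken in the analytic category. The projection $f:Y\to X$ is a $\CC^*$-bundle. It has no higher direct images on coherent sheaves, and averaging over the circle makes $\FF$ a direct summand of $f_*f^*\FF$. So it suffices to prove that $H^i(Y,\FF)=0$ for $i>q$ and every coherent sheaf $\FF$ on $Y$.

Consider the relative de Rham complex
$$\mathcal C^\bullet=\pi_*(\pi^*\FF\otimes\Omega^\bullet_{W/Y})\ .$$
Over a small Stein open set $U\subset Y_a$, its sections are the entire forms on $\CC^{r-1}$ with values in the Fr\'echet space $\FF(U)$. By the Poincar\'e lemma, it is a resolution of $\FF$. Its terms are acyclic, because $\pi$ is a Stein morphism and $W$ is Stein. The integrals \eqref{integral}, taken in all degrees, map $\mathcal C^\bullet$ to the \v Cech resolution of $\FF$ for the Stein covering $\{Y_a\}$, and induce the identity on $\FF$. Consequently every class in $H^i(Y,\FF)$ is represented by $I(\omega)$ for some closed form $\omega\in\Gamma(Y,\mathcal C^i)$.

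Over a small Stein open set $U\subset Y_\tau$, expand $\omega=\sum f_l\,\omega_l$ in the basis forms $\omega_l$, with $f_l\in\FF(U)$. Since $\omega$ is entire, $f_l$ tends to zero faster than any exponential in $\deg\omega_l$, in every continuous seminorm. By proposition \ref{split}, the functions $y_\tau(\omega_l)$ grow at most exponentially in $\deg\omega_l$ on every compact set. Therefore
$$y_\tau(\omega)=\sum_l y_\tau(\omega_l)\,f_l$$
converges in $\FF(U)$. This formula is the unique continuous extension of $y_\tau$ from polynomial closed forms to entire closed forms. It thus defines a section of $\FF$ over $Y_\tau$, and the identity $I=\delta y$ persists by continuity. So $I(\omega)$ is the coboundary of $y(\omega)$.
\end{proof}

\section{Some examples}\label{examples}

\subsection{} Let $P$ be a projective variety. Following Ottem \cite{O}, a closed subscheme $V\subset P$ of codimension $c\ge1$ is called {\it ample} if the exceptional divisor of its blow-up is $(c-1)$-ample. Neither $V$ nor $P$ need be smooth.

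\begin{Cor}\label{ample}
If $V\subset P$ is ample of codimension $c$, then
$$\acd(P-V)=\cd(P-V)=c-1\ .$$
\end{Cor}

\begin{proof}
The upper bounds come from the blow-up, the analytic one by theorem \ref{main}. A general linear section of $P$ of dimension $c-1$ misses $V$. It is projective, so it carries a coherent sheaf with nonzero $H^{c-1}$, both algebraically and analytically.
\end{proof}

\subsection{} Ottem's construction shows why theorem \ref{main} cannot be reduced to \cite{AG}. Let $V\subset\PP^n$ be a smooth Enriques surface. Since $b_1(V)=0$, it is an ample subvariety \cite[\S7]{O}. So $X=\PP^n-V$ has $\acd X=n-3$. An $(n-2)$-complete manifold of dimension $n$ has the homotopy type of a complex of dimension at most $2n-3$. But
$$H^{2n-2}(X,\ZZ)\simeq H_2(\PP^n,V;\ZZ)$$
maps onto $H_1(V,\ZZ)=\ZZ/2$. Thus $X$ is not $(n-2)$-complete.

\subsection{} A vector bundle $E$ is called $q$-ample if $\OO(1)$ is $q$-ample on the bundle $\PP(E)$ of one-dimensional quotients.

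\begin{Cor}
Let $E$ be a $q$-ample bundle of rank $c$ on a projective variety $P$, and let $V$ be the zero locus of a nonzero section. Then $\acd(P-V)\le q+c-1$.
\end{Cor}

\begin{proof}
The section defines a $q$-ample divisor in $\PP(E)$. Its complement is a bundle of affine spaces of dimension $c-1$ over $P-V$. The relative de Rham complex of this bundle resolves any coherent analytic sheaf on $P-V$, and has length $c-1$. By theorem \ref{main}, its terms have no cohomology above degree $q$.
\end{proof}

\section{Some remarks on the general question}\label{remarks}

Positivity of the boundary enters only through \eqref{cone}. What it supplies is linearity: a class with coefficients in $G^{-n}$ is killed by allowing poles of order $O(n)$ along $D$. If one assumes only that $\cd X\le q$, each such class is killed by poles of some finite order, but we have no bound for that order. We also use the fact that the cohomology vanishes at each large order of pole separately, and not merely in the limit. That is what keeps the error term in \eqref{approx} in its original bidegree. Removing these two uses of $q$-ampleness would prove \eqref{question} for all quasi-projective $X$. We have not been able to do so.

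\end{document}
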